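# Viscous self-similar implosion for the three-dimensional compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, exactly backward self-similar blow-up solutions of the barotropic Navier–Stokes equations in $\mathbb R^3$, with pressure proportional to $\rho^\gamma$ and viscosities proportional to $\rho^\delta$. They exist for every $\delta\ge0$ once $\gamma$ is large enough, and for all $\gamma\ge 7+10\delta$ when $\delta<1$. We then obtain implosion from smooth data that have positive density and are constant outside a ball. Implosion was previously known only for $\delta<1/2$ and $\gamma<1+2/\sqrt3$. Our range includes constant viscosity with any $\gamma\ge7$, and the shallow-water viscosity $\delta=1$ with large $\gamma$.

## 1. Introduction

Consider, in $\mathbb R^3$,

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
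\rho(\partial_tu+u\cdot\nabla u)+\tfrac1\gamma\nabla\rho^\gamma=\operatorname{div}(\rho^\delta\,\mathbb Su). \tag{1.1}
$$

Here $\mathbb Su=\mu_1(\nabla u+\nabla u^{\top})+\mu_2(\operatorname{div}u)I$, with $\mu_1>0$, $2\mu_1+3\mu_2\ge0$, $\gamma>1$ and $\delta\ge0$. A solution *implodes* if its density becomes unbounded in finite time. The basic question is which viscosity laws prevent this for smooth data without vacuum.

### Previous results

For $\delta=0$, Merle, Raphaël, Rodnianski and Szeftel [14] proved implosion for $1<\gamma<1+2/\sqrt3$ outside a countable set. Later work treated $\gamma=7/5$ with density bounded below [1], $\gamma=5/3$ [16], and non-radial data [2]. Chen, Liu and Zhu [3] reached $0<\delta<\delta^*(\gamma)<1/2$ in the same range of $\gamma$. Gu and Huang [8] added capillarity or heat conduction.

All these solutions converge to a self-similar solution of the *Euler* equations. The restrictions on $(\gamma,\delta)$ are what make viscosity negligible.

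For larger $\delta$ the known results point the other way. Under the Bresch–Desjardins relation $\mu_2=2(\delta-1)\mu_1$, radial solutions are globally regular if $\delta=1$ and $\gamma<3$ [4], or if $7-2\sqrt{10}<\delta<1$ and $\gamma<6\delta-3$ [5]; see also [10]. For $\delta>1$, Huang and Li [9] found breakdown through vacuum formation at a wall, with bounded density. As observed in [3], one would expect a viscosity that grows strongly with the density to suppress implosion.

Exact backward self-similar singularities, of the kind proposed by Leray, are excluded for incompressible flow under natural integrability assumptions [15]. For heat-conducting compressible flow there are nonexistence theorems under smallness assumptions [7].

### Results

The scaling that leaves every term of (1.1) invariant has exponents

$$
k=\frac{2}{\gamma+1-2\delta},\qquad \sigma=\frac{(\gamma-1)k}{2}=1-(1-\delta)k,\qquad \lambda=1+\sigma .
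$$

Put $L(t)=(\lambda(T-t))^{1/\lambda}$ and $\langle y\rangle=(1+|y|^2)^{1/2}$.

**Theorem 1.** *For every $\delta\ge0$ and all admissible $\mu_1,\mu_2$ there is $\gamma_0<\infty$ with the following property. If $\delta<1$, one may take $\gamma_0=7+10\delta$.*

*For every $\gamma\ge\gamma_0$ there is a smooth radial pair $(R,U)$ on $\mathbb R^3$ such that*

$$
\rho_{\rm ss}=L^{-k}R(x/L),\qquad u_{\rm ss}=L^{-\sigma}U(x/L) \tag{1.2}
$$

*solves (1.1) for $t<T$. For all $j\ge0$ it satisfies*

$$
R\asymp\langle y\rangle^{-k},\quad |\nabla^{j+1}\log R|\le C_j\langle y\rangle^{-j-1},\quad |\nabla^jU|\le C_j\langle y\rangle^{-\sigma-j},\quad (y+U)\cdot y\ge c|y|^2. \tag{1.3}
$$

**Theorem 2.** *For the same parameters there are $T>0$ and radial data, with $\rho_0>0$ and $(\rho_0-1,u_0)\in C_c^\infty(\mathbb R^3)$, whose solution is smooth on $[0,T)$ and implodes at time $T$. On $[0,T)$ the density has a positive lower bound, $(\rho,u)$ is bounded for $|x|\ge1$, and*

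$$
\Big|\log\frac{\rho}{\rho_{\rm ss}}\Big|+(L+|x|)^{\sigma}|u-u_{\rm ss}|\le C(L+|x|)\qquad(|x|\le1).
$$

*In particular,*

$$
\rho(t,0)\sim c\,(T-t)^{-\frac1{\gamma-\delta}},\qquad \|u(t)\|_{L^\infty}\asymp(T-t)^{-\frac{\gamma-1}{2(\gamma-\delta)}}.
$$

Thus no power-law viscosity prevents implosion by itself, and the three-dimensional regularity theorems [4, 5] become false for large $\gamma$. To our knowledge these are the first implosions with $\delta\ge1/2$, the first with $\gamma\ge1+2/\sqrt3$, and the first in which viscosity acts at leading order. The case $\delta=0$, $\gamma=7$ is the Tait model of water.

We do not determine the optimal range of $\gamma$. For constant viscosity, implosion with $1+2/\sqrt3\le\gamma<7$ remains open. Some lower bound is necessary in Theorem 1: by Remark 2.4, $\gamma_0$ must exceed $1+(\sqrt2+2\sqrt\delta)^2$.

### Idea of the proof

We shoot on the central density $R(0)$. If it is large, the solution is trapped in a subsonic regime. For a suitable smaller value, a viscous shock surrounds a light core, and the flow outside it ends in a runaway expansion. The profile lies on the boundary of the second behavior.

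The main difficulty is that a boundary solution could contain infinitely many shocks. We exclude this by counting zeros.

The picture was suggested by the collapsing cavities of Hunter and Lazarus [11, 13], and by Zababakhin's critical Reynolds number for bubble collapse [18]. Lemma 3.2 uses the familiar fact that a folded focus has no canards [17]. The proof of Theorem 2 follows the finite-codimension strategy of [14, 1], with a weight adapted to an outgoing flow as in [6]. No computer assistance is used.

## 2. The profile equation

Rescale $t$ and $x$ by a common factor so that $2\mu_1+\mu_2=1$. Then $\kappa:=4\mu_1\in(0,3]$. Write $r=|y|$ and $U=(w(r)-1)y$, and set

$$
A=3-k,\quad a=A-3w,\quad b=A-w,\quad X=k+\operatorname{div}U,\quad Z=X+a,
$$

$$
B=X-k+\kappa(1-w),\qquad N(w)=wa-(1-w)(w+\sigma)=-2w^2+(2+\sigma-k)w-\sigma .
$$

The pair (1.2) solves (1.1) exactly when

$$
(y+U)\cdot\nabla R=-XR,\qquad R\big(\sigma U+(y+U)\cdot\nabla U\big)+R^{\gamma-1}\nabla R=R^\delta\nabla X+B\nabla R^\delta .
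$$

Note that $\sigma U+(y+U)\cdot\nabla U=(wX+N)y$. Let $'=d/d\zeta=rw\,d/dr$, and define

$$
M=r^2R^{1-\delta}w,\qquad h=\frac{R^{\gamma-1}}{r^2w},\qquad q=Mh=R^{\gamma-\delta}.
$$

Here $M$ is a local Reynolds number, and $w/h$ is the squared Mach number in the similarity frame. The equations become $r'=wr$, $R'=-XR$, and

$$
\begin{aligned}
w'&=wZ, & h'&=-h(\gamma X+b),\\
X'&=M\big[(w-h)X+N\big]+\delta XB,\qquad & M'&=M(b+\delta X).
\end{aligned}\tag{2.1}
$$

Since $(r^3Rw)'=A\,r^3Rw$, we normalize $\zeta$ by $r^3Rw=e^{A\zeta}$. We refer to $\zeta$ as time. Put

$$
\Theta=hw^\gamma,\qquad p=\frac h\gamma-\frac XM,\qquad w_0=\frac A3,\qquad w_*=\frac{(\gamma-1)A}{3\gamma-1}<w_0 .
$$

Direct computation gives

$$
\Theta'=(3\gamma-1)(w_*-w)\Theta,\qquad (Rw)^{3\gamma-1}=e^{2A\zeta}\Theta^3, \tag{2.2}
$$

$$
\Big(\frac ZM\Big)'=w'-(1-w)(w+\sigma)-hX-\frac{(3w+b)Z+\delta(3-\kappa)(1-w)X}{M}, \tag{2.3}
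$$

$$
p'=-wX-N-bp-\delta(B-X)\frac XM. \tag{2.4}
$$

We work in one of two cases:

- **(I)** $0\le\delta<1$ and $\gamma\ge7+10\delta$;
- **(II)** $\delta\ge0$ is fixed and $\gamma$ is sufficiently large.

In both cases $\gamma\ge7$, $\gamma>\delta$, $0<k\le\frac14$ and $\frac34\le\sigma\le2$.

**Lemma 2.1.** *The roots of $N$ are real and satisfy $\frac12\le w_-<w_+<w_*$. With $d=2(w_+-w_-)$,*

$$
(a+b+d)^2<4(\gamma+1)ad\quad\text{at }w=w_- . \tag{2.5}
$$

*In case (I), also $w_-<0.6$ and $d>0.47$.*

*Proof.* Let $j=\delta k$. In case (I), $0\le j\le k$ and $k+j\le\frac14$. Hence $N(0.6)=0.08-0.2k-0.4j>0$. The discriminant $d^2=(1+2k-j)^2-8k$ decreases in $k$, so

$$d^2\ge\tfrac14-j+9j^2\ge\tfrac29 .$$

Put $x=3-j$. At $w_-$ we have $a+b=x+d$ and $4a=3+2k-3j+3d\ge x+3d$. Since $x^2\le9<4dx+20d^2$, we get $(x+2d)^2<8d(x+3d)$. This implies (2.5).

In case (II), as $\gamma\to\infty$, we have $N\to(2w-1)(1-w)$, $d\to1$ and $a(w_-)\to\frac32$. So (2.5) holds.

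In both cases $N(\frac12)=-j/2\le0$, so $w_-\ge\frac12$. Finally, $2(1-w_-)(1-w_+)=k$ gives

$$1-w_+\ge k>\frac{k(1+\sigma)}{3\sigma+k}=1-w_* .\qquad\square$$

### Regular orbits

In the variables $(w,X,R,r^2)$ the system is smooth and autonomous. For each $R_0>0$, the point $(w_0,0,R_0,0)$ is an equilibrium with eigenvalues

$$-3w_0,\qquad -R_0^{\gamma-\delta}-\delta k(1-\kappa/3),\qquad 0,\qquad 2w_0 .$$

Its unstable manifold is a smooth graph over $r^2$ and depends continuously on $R_0$. It therefore defines a solution $(R,U)$ that is smooth near $y=0$, with $R(0)=R_0$. We call its maximal continuation a *regular orbit*, or simply an orbit.

Since $N(w_0)<0$, expansion gives $X=X_1r^2+O(r^4)$ and $Z=\frac25X_1r^2+O(r^4)$, with $X_1<0$. We will often use that $X'=MN(w)$ at every zero of $X$.

An orbit is a *profile* if it exists for all $r$ and satisfies (1.3). It *escapes* if it enters

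$$\mathcal O=\{w>1,\ Z>0,\ 3wh<w-1\}.$$

**Lemma 2.2.** *Every regular orbit has the following properties.*

*(a) If $X\ge0$ at some time, then $w>w_-$ at that time.*

*(b) $\mathcal O$ is forward invariant. The orbit can be continued as long as it stays outside $\mathcal O$.*

*(c) If $w$ reaches $2$ from below while $\Theta\le2$, the orbit has entered $\mathcal O$.*

*(d) If at some time $w\le1$, $X\ge6$ and $F:=6(w-h)+N>0$, the orbit escapes.*

*Proof.* (a) On $\{X\ge0,\ w\le w_-\}$ we have $w'>0$ and $N\le0$. So this set is backward invariant. But $w\to w_0$ as $\zeta\to-\infty$.

(b) In $\mathcal O$ we have $X>0$, so $w$ increases and $wh=R^{\gamma-1}/r^2$ decreases. If $Z$ reached $0$, then $0<X=-a<3w$, and (2.3) would give $Z'>0$. This proves invariance.

Now consider a bounded time interval spent outside $\mathcal O$. By (2.2), $\Theta$ is bounded. Since $wh=\Theta w^{1-\gamma}$, the function $w$ cannot increase when it is large, so it is bounded. Hence $r$ and $Rw$ are bounded above and below, and $M$ is bounded.

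Where $X<0$, (2.1) gives $X'\ge-C(1+|X|)$, so $X$ is bounded below. From $(\log w)'=X+a$ we get $w\ge c$ and $\int|X|\le C$. Then $|X'|\le C(1+|X|)^2$, and Gronwall's inequality bounds $X$.

(c) At some earlier time $w>1.9$ and $Z>0$. There $3wh\le6\cdot1.9^{-6}<w-1$.

(d) While $X\ge6$ and $w\le2$, we have $w'\ge w$, $h'<0$, $B>0$ and $F'=(6+N_w)w'-6h'>0$. At $X=6$ we have $X'=MF+6\delta B>0$. Thus $w$ increases to $2$. At $w=1$, the inequality $F>0$ gives $\Theta=h<1$, and $\Theta$ decreases afterwards. Apply (c). $\square$

**Lemma 2.3.** *A non-escaping orbit with $X>0$ for all large $\zeta$ is a profile.*

*Proof.* From $w'\ge wa$ we get $\liminf w\ge w_0$. So $r\to\infty$, and $wh\to0$ exponentially.

Since the orbit avoids $\mathcal O$, either $\limsup w\le1$, or $w$ eventually decreases to a limit greater than $1$. In the second case $Z\le0$, $X$ is bounded, and (2.3) gives $(Z/M)'\ge w'+c$. This forces $Z>0$, a contradiction.

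Thus $\limsup w\le1$, and $M$ grows exponentially. If $X\ge6$ at a late time, then $X$ keeps increasing and $w$ reaches $2$. So $X$ is bounded.

We use an elementary fact, obtained by integrating from $+\infty$:

$(*)$ If $f'=\Gamma(f+g)$, where $\Gamma\to+\infty$, $g=O(e^{-c\zeta})$, and $f$ grows at most exponentially, then $f=O(e^{-c\zeta})$.

The function $f=X+N/(w-h)$ satisfies

$$
f'=M(w-h)f+g_1,\qquad g_1=\delta XB+\Big(\frac N{w-h}\Big)'=O(1).
$$

Also

$$
w'=(1-w)(w+\sigma)+O(h+|f|).
$$

By $(*)$, $f\to0$ exponentially. Hence $w\to1$, $X\to k$ and $g_1\to0$ exponentially. It follows that

$$r\asymp e^\zeta,\qquad R\asymp e^{-k\zeta},\qquad M\asymp e^{\lambda\zeta},\qquad h\asymp e^{-2\lambda\zeta}.$$

A second use of $(*)$ gives $f=O(e^{-(\lambda+c)\zeta})$. Therefore $w-1$ and $X-k$ are $O(e^{-\lambda\zeta})$.

Suppose $X^{(i)}=O(e^{-\lambda\zeta})$ for $1\le i<j$. By (2.1), the derivatives of $w$, $h$ and $1/M$ of orders $1,\dots,j$ obey the same bound, and $X^{(j)}$ grows at most exponentially. Divide the equation for $X$ by $M$ and differentiate $j$ times. This gives

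$$X^{(j+1)}=M\big[(1+o(1))X^{(j)}+O(e^{-\lambda\zeta})\big].$$

By $(*)$, $X^{(j)}=O(e^{-\lambda\zeta})$. Since $r\partial_r=w^{-1}\partial_\zeta$ and $\inf w>0$, (1.3) follows. $\square$

**Remark 2.4 (nonexistence).** Suppose only that $0<k<3$ and $\delta\ge\frac14(\sqrt{\gamma-1}-\sqrt2)^2$. The latter condition is equivalent to $\sqrt\sigma+\sqrt k\ge\sqrt2$, which implies $N\le0$ on $(0,1]$.

Any smooth radial solution of the form (1.2) with $R>0$ has $r^3Rw=A\int_0^rRs^2\,ds>0$, so it is a regular orbit. While $X<0$ we have $w<w_0$, so $N\le0$ and $X$ cannot reach $0$. Hence $R$ is increasing, and no decaying profile exists.

## 3. The inviscid limit

For large $M$, system (2.1) reduces formally to

$$
w'=w(X_e+a),\qquad h'=-h(\gamma X_e+b),\qquad X_e=\frac{N(w)}{h-w}. \tag{3.1}
$$

We consider (3.1) for $w,h\ge0$, away from the sonic line $h=w$. The equation for $\Theta$ in (2.2) still holds. The next lemma is a case of Tikhonov's theorem.

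**Lemma 3.1.** *Let $(w_e,h_e)$ solve (3.1) on $[0,S]$ with $h_e>w_e$, or on $[-S,0]$ with $h_e<w_e$. Take a sequence of solutions of (2.1), translated in time, with $(w,h)(0)\to(w_e,h_e)(0)$, $X(0)$ bounded and $M(0)\to\infty$. Then $(w,h,X)\to(w_e,h_e,X_e)$ at the other end of the interval.*

*Proof.* Put $f=X-X_e(w,h)$. As long as $(w,h)$ is near the reduced solution and $|f|\le|f(0)|+1$, the derivative $(\log M)'$ is bounded and $f'=-M(h-w)f+O(1)$. Hence

$$|f|\le Ce^{-cM(0)|\zeta|}+C/M(0).$$

Gronwall's inequality for $(w,h)$ closes the bootstrap and gives the convergence. $\square$

**Lemma 3.2.** *Suppose a bounded solution of (3.1) with $\Theta>0$ ceases to exist in finite time. Then it converges to a point $(\bar w,\bar w)$ with $\bar w>0$ and $\bar w\ne w_-$. Moreover $N(\bar w)\ge0$ at a forward endpoint, and $N(\bar w)\le0$ at a backward endpoint.*

*Proof.* We must have $w-h\to0$, and $\Theta$ has a positive limit. This gives convergence. The sign conditions follow from

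$$\tfrac12\big((w-h)^2\big)'\longrightarrow-(\gamma+1)\bar wN(\bar w).$$

Multiply the vector field by $w-h$. The resulting polynomial field vanishes at $(w_-,w_-)$. In the coordinates $(w-w_-,\,w-h)$, its linearization there is

$$w_-\begin{pmatrix}-d&a\\-(\gamma+1)d&a+b\end{pmatrix}.$$

By (2.5) the eigenvalues are not real. A trajectory converging to this point must therefore spiral and cross $h=w$. So $\bar w\neq w_-$. $\square$

Fix $w_1\in(w_+,w_*)$, and put $\Theta_+=w_+^{\gamma+1}$.

**Lemma 3.3.** *There are $\Theta_1\in(\Theta_+,w_1^{\gamma+1})$ and $\eta>0$ such that no regular orbit contains a point with $|X|\le7$, $M\ge1/\eta$, and either*

$$\text{(a) } w=w_1,\ \Theta\le\Theta_1,\qquad\text{or}\qquad\text{(b) } w\le w_*,\ h\le\eta .$$

*Proof.* Call a point with $0\le h<w$ *forbidden* if its backward trajectory under (3.1) reaches $\{w<w_-\}$ within $\{h<w\}$. This is a relatively open condition.

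On $\{h<w<w_-\}$ we have $X_e>0$. By Lemmas 3.1 and 2.2(a), a sequence of points on regular orbits with $|X|\le7$ and $M\to\infty$ cannot have $(w,h)$ converging to a forbidden point.

Nor can $(w,h)$ converge to $(0,0)$. In that case $X'\le-\sigma M/2$ while $|X|\le7$. So $X$ would be nonnegative within backward time $o(1)$, contradicting Lemma 2.2(a).

On $h=0$ the reduced equation is $w'=(1-w)(w+\sigma)$. Thus all points $(w,0)$ with $0<w\le w_*$ are forbidden. Compactness gives (b).

Now start from $w=w_1$ and $0<\Theta\le\Theta_+$, and suppose this point is not forbidden. We have $w'>0$ on $\{w=w_1,\ h<w\}$. So the backward trajectory stays in $w_-\le w\le w_1$, and $\Theta$ decreases exponentially along it.

A finite endpoint would have $\bar w\in[w_-,w_+)$, which Lemma 3.2 excludes. If the trajectory exists for all negative times, then $h\to0$ and $w'\ge c>0$ near $-\infty$, which is also impossible.

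Hence the compact segment $\{w=w_1,\ 0\le\Theta\le\Theta_+\}$ consists of forbidden points. So does a slightly longer segment. Compactness gives (a). $\square$

**Lemma 3.4.** *Assume (I), and let $H>\eta$. There is $w_2>0$ such that every solution of (3.1) starting in $(0,w_2]\times[\eta,H]$ reaches, within $\{h>w\}$, a point where $w<w_+$ and $X_e=7$.*

*Proof.* Let $\Lambda=h-w-c(w_+-w)$. On the line $\Lambda=0$ we have $X_e=2(w-w_-)/c$ and $\Lambda'=-\Psi_c(w)$, where

$$\Psi_c=h(\gamma X_e+b)-(c-1)w(X_e+a)$$

is a quadratic polynomial in $w$.

Take first $c=c_0:=2\gamma w_-/A<\gamma$. Then $\gamma X_e+b=(A/w_--1)w$, so $\Psi_{c_0}/w$ is affine. Put $Q=(A-w_-)w_+/w_-$. The values of $\Psi_{c_0}/w$ at $0$ and at $w_+$ are at least

$$c_0(Q-A)\qquad\text{and}\qquad Q-d-c_0\,a(w_+).$$

By Lemma 2.1, $Q\ge(A-0.6)(1+d/1.2)$. Hence $Q>A$ and $Q\ge2.15+1.79d$.

Next, $1-w_+=k/(2(1-w_-))\le1.25k$, so $a(w_+)\le2.75k$. Since $\delta k\le\frac18$, we have $\gamma k=2-k+2\delta k\le\frac34A$, so $c_0k\le0.9$. Therefore

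$$Q-d-c_0\,a(w_+)\ge0.79d-0.325>0.$$

Now fix $c\in(c_0,\gamma)$ close to $c_0$. Then $\Psi_c(0)>0$, and $(\Psi_c(w)-\Psi_c(0))/w>0$ on $[0,w_+]$. So $\Psi_c>0$ on $[0,w_+]$.

Consider the triangle $D=\{0<w<h,\ \Lambda<0\}$. The coefficient of $X_e$ in $\Lambda'$ is $(c-1)w-\gamma h<0$. In $D$ we have $X_e\ge2(w-w_-)/c$ for $w\ge w_-$. For $w\le w_-$, $X_e$ is continuous up to the line. Hence $\Lambda'<0$ at all points of $D$ with $|\Lambda|$ small.

A solution in $D$ thus stays a positive distance from the line. Since $\Theta$ grows exponentially in $D$, the solution ceases to exist in finite time. By Lemma 3.2 its endpoint has $\bar w\in(w_-,w_+)$, so $X_e\to+\infty$.

Finally, on the invariant axis $w=0$ we have $X_e<0$ and $h'=\gamma\sigma-Ah$. So $h\to\gamma\sigma/A=c_0w_+<cw_+$. By continuity, the stated solutions enter $D$ if $w_2$ is small. $\square$

## 4. The shooting argument

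Let $m=w/h=w^{\gamma+1}/\Theta$. Then

$$
m'=m\big((\gamma+1)X+a+b\big),\qquad X'=q\big[(m-1)X+mN/w\big]+\delta XB. \tag{4.1}
$$

Choose $\varepsilon>0$ with $(1-\varepsilon)\Theta_1>\Theta_+$ and $(1+\varepsilon)\Theta_1<w_*^{\gamma+1}$. Then choose $K$ with

$$K\varepsilon\ge3,\qquad K\varepsilon^2\ge1+\max_{w>0}N/w,\qquad K(1-w_*)>3\gamma .$$

Define

$$\mathcal T=\{\zeta>\zeta_*,\ \ \Theta>\Theta_1,\ \ m<1+\varepsilon,\ \ w<K,\ \ X<K(1-m)\}.$$

By (2.2), taking $\zeta_*$ large makes $q$ as large as we wish on $\{\zeta\ge\zeta_*,\ \Theta\ge\Theta_1,\ w\le K\}$.

For large $\zeta_*$, the vector field points strictly into $\mathcal T$ on each face:

- If $\Theta=\Theta_1$, then $w<w_*$, so $\Theta'>0$.
- If $m=1+\varepsilon$, then $X\le-3$, so $m'<0$.
- If $w=K$, then $Z\le3-2K<0$.
- If $X=K(1-m)$, then $(X+Km)'=q[-K(1-m)^2+mN/w]+O(1)$. The bracket is at most $-1$ for $m\le1-\varepsilon$. For $m\ge1-\varepsilon$ it is at most $-c$, because $w^{\gamma+1}\ge(1-\varepsilon)\Theta_1>\Theta_+$.

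Thus $\mathcal T$ is forward invariant. We call an orbit *trapped* if it enters $\mathcal T$. Since $m>3$ in $\mathcal O$, the trapped and the escaping values of $R_0$ form disjoint open sets.

**Lemma 4.1.** *If $\zeta_*$ is large enough, the following hold.*

*(a) Every orbit with sufficiently large $R_0$ is trapped.*

*(b) If $w=w_1$, $w'=0$ and $\Theta>\Theta_1$ at a time $\zeta>\zeta_*$, the orbit is trapped.*

*(c) If an untrapped orbit has $X<0$ and $w<w_*$ at a time $\zeta_0>\zeta_*$, then $\Theta<2$ at all later times.*

*(d) If $w\le2$ on $[\zeta_0,\zeta]$ and $\Theta(\zeta)\le2$, then $(Mw^{-\delta})(\zeta)\ge ce^{c\zeta}$. Here $c>0$ depends on the orbit only through $\zeta_0$ and a lower bound for $(Mw^{-\delta})(\zeta_0)$.*

*(e) A non-escaping orbit with $w\ne w_1$ for all large $\zeta$ is trapped or is a profile.*

*Proof.* (a) The orbit starts in the rectangle $\{-a(w_*)<X<0,\ w_*<w<w_0\}$, with $m\to0$ as $\zeta\to-\infty$. While it stays there, $q\ge R_0^{\gamma-\delta}$. Fix a small $m_1\in(0,1)$. By (4.1), for large $R_0$ the orbit cannot leave the rectangle while $m\le m_1$.

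If $m$ reaches $m_1$, then (2.2) gives $e^{2A\zeta}\ge cR_0^{3\gamma-1}$ at that time. So for large $R_0$ the orbit is in the rectangle, with $m\le m_1$, at time $\zeta_*+1$. It is then in $\mathcal T$.

(b) Here $X=-a<0$. If $m\le1$, the point lies in $\mathcal T$. Otherwise, as long as $m\ge1$ and $Z\le0$, the function $\Theta$ grows exponentially and $w^{\gamma+1}>\Theta_1$. At any zero of $Z$ we therefore have $Z'=X'\le-cq+C<0$. Thus $Z\le0$ persists until $m=1$, and the orbit is then in $\mathcal T$.

(c) At any point with $\zeta>\zeta_*$, $w\le w_*$ and $\Theta\ge1$, we have $m\le w_*$. As the orbit is untrapped, $X\ge K(1-w_*)>3\gamma$ there, and $w>\frac12$ by Lemma 2.2(a). In particular $\Theta(\zeta_0)<1$.

On a maximal interval where $\Theta>1$, the inequality $w\le w_*$ can thus hold only on an initial subinterval. Its length is less than $(\log2)/(3\gamma)$. On it $\Theta'\le3\gamma\Theta$, and afterwards $\Theta$ decreases.

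(d) If $\delta<\frac13$, use $(\log(Mw^{-\delta}))'=b-\delta a\ge(1-\delta)b\ge\frac12$. If $\delta\ge\frac13$, use the following consequence of (2.2):

$$(Mw^{-\delta})^{3\gamma-1}=e^{2A(\gamma-\delta)\zeta}\,\Theta^{1-3\delta}.$$

(e) Suppose $w<w_1$ eventually. Then $\Theta\to\infty$ and $m\to0$. Since $w$ is bounded, $X<1$ at arbitrarily late times. So the orbit is trapped.

Suppose $w>w_1$ eventually. Then $X$ can cross zero only downward, so it eventually has one sign. If it is positive, apply Lemma 2.3.

If it is negative, then $w<1$ eventually. At any late time with $m\le1$, the orbit is in $\mathcal T$. If there is no such time, then $\Theta<1$, and $M\to\infty$ by (d). Now $X'\le-cM+\delta XB$ forces $X\le-3$ eventually, which contradicts $w>w_1$. $\square$

**Proposition 4.2.** *If some regular orbit escapes, then some regular orbit is a profile.*

*Proof.* The set of escaping values of $R_0$ is open and bounded above. Let $R_*$ be the right endpoint of one of its components. The orbit of $R_*$ neither escapes nor is trapped. By Lemma 4.1(e), it suffices to show that $w-w_1$ does not have arbitrarily late zeros on this orbit.

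Suppose it does. Then it has a zero $\zeta_0>\zeta_*$ with $w'\le0$, where $X<0$ and $w<w_*$. These two inequalities hold at $\zeta_0$ for all $R_0$ in an interval $J=[R_*-\epsilon,R_*]$. We take $J$ so small that all its points other than $R_*$ escape. No orbit in $J$ is trapped.

Let $R_0\in J$, and let $\zeta>\zeta_0$ be a double zero of $w-w_1$. The orbit has not yet entered $\mathcal O$. By Lemmas 4.1(c) and 2.2(c), $\Theta<2$ and $w<2$ on $[\zeta_0,\zeta]$. By Lemma 4.1(b), $\Theta(\zeta)\le\Theta_1$. Since $X(\zeta)=-a(w_1)$, Lemma 3.3(a) gives $M(\zeta)<1/\eta$. Lemma 4.1(d) then bounds $\zeta$, uniformly on $J$.

So there is $\zeta_1$ such that all zeros after $\zeta_1$ are simple, for every $R_0\in J$. Increasing $\zeta_1$ and shrinking $J$, we may assume that all these orbits exist at $\zeta_1$ and have $w(\zeta_1)\ne w_1$.

An escaping orbit has no zeros once it is in the open set $\mathcal O$. Hence the number of zeros after $\zeta_1$ is finite and locally constant on $J\setminus\{R_*\}$. It is therefore constant there. But the orbit of $R_*$ has infinitely many simple zeros, and any finite number of them persists for nearby $R_0$. This is a contradiction. $\square$

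## 5. Existence of an escaping orbit

We first control the orbit near the origin, uniformly in $\gamma$ and $R_0$.

**Lemma 5.1.** *Given $\delta$ and $M_1$, there are $\epsilon_0,C>0$ with the following property. On any interval $(-\infty,\zeta]$ where $M\le M_1$ and $|X|+|a|\le\epsilon_0$,*

$$M'\ge M,\qquad |X|+|a|+|\log(R/R_0)|\le CkM .$$

*Proof.* Since $1-w=(k+a)/3$, we have $|N|\le C(k+|a|)$ and $B\le|X|+|a|$. Choose $\epsilon_0$ so that $b+\delta X\ge1$, $\delta B\le\frac12$ and $w\le\frac43$.

The term $-qX$ in (2.1) is damping, and $a'=-3w(X+a)$. Hence $\Sigma=(16|X|+|a|)/M$ satisfies

$$\Sigma'\le Ck+\big(CM-\tfrac14\big)\Sigma .$$

Now $\Sigma$ is bounded at $-\infty$, and $\int_{-\infty}^\zeta M\le M(\zeta)\le M_1$. So $\Sigma\le Ck$. Finally, integrate $(\log R)'=-X$. $\square$

**Proposition 5.2.** *In case (I), some regular orbit escapes or is a profile.*

*Proof.* Suppose not, and let $R_0\to0$. Since $\delta<1$, Lemma 5.1 and a continuity argument show that, uniformly on each fixed ball $r\le Y$,

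$$M\to0,\qquad X=O(M),\qquad w\to w_0,\qquad R/R_0\to1. \tag{5.1}$$

Let $\zeta_0$ be the time at which $r=1$. There $h\to0$ and $\Theta\to0$.

*Step 1: a bound for $h$.* Put $G=w+h/\gamma+X_-/M$, where $X_\pm=\max(\pm X,0)$. For $w\le2$ we have $b\ge\frac34$ and $B-X\le b$. By (2.4) and (2.1),

$$
G'\le1-(1-\delta)\,b\,(G-w)\quad\text{if }X<0,\qquad 
G'=(w-h)X+wa-\frac{bh}\gamma\quad\text{if }X>0 .
$$

So $G$ decreases when it is large. Hence $h\le H$ after $\zeta_0$ as long as $w\le2$, with $H>\eta$ independent of small $R_0$.

Take $w_2$ from Lemma 3.4. Fix $\theta\in(0,\Theta_1)$ with $2^\gamma\theta\le\frac14$ and $\sqrt{H\theta}\le\eta w_2^\gamma$. By Lemma 2.2(a) and (d),

$$X<6\quad\text{whenever } w\le1\text{ and }\Theta\le\theta. \tag{5.2}$$

Indeed, $X\ge6$ would give $w>w_-\ge\frac12$, $h\le\frac14$ and $F\ge\frac32-k>0$. By Lemma 2.2(c), $w<2$ after $\zeta_0$ as long as $\Theta\le\theta$.

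*Step 2: $\Theta$ reaches $\theta$ after $\zeta_0$.* Otherwise the orbit is untrapped. By Lemma 4.1(e), $w-w_1$ then has arbitrarily late zeros, and hence arbitrarily late zeros with $w'\ge0$. At those zeros $-3\le X<6$, and $M\to\infty$ by Lemma 4.1(d). This contradicts Lemma 3.3(a).

*Step 3: passage to the inviscid limit.* Let $\zeta_1>\zeta_0$ be the first time with $\Theta=\theta$. There $w\le w_*$, $h\ge\theta$ and $X<6$. By (5.1), $r(\zeta_1)\to\infty$. Since $(Rw)^{\gamma-1}=r^2\Theta$, also $R(\zeta_1)\to\infty$.

Let $\zeta_2\ge\zeta_1$ be the first time with $X\ge-7$. Between these times $w$ decreases, $R$ and $\Theta$ increase, $h'\ge6\gamma h$ and $\Theta'\le3\gamma\Theta$. Since $h\le H$, the time $\zeta_2$ is finite. At $\zeta_2$,

$$|X|\le7,\qquad w\le w_*,\qquad \theta\le\Theta\le\sqrt{H\theta},\qquad M\ge R^{\gamma-\delta}/H\to\infty .$$

Lemma 3.3(b) gives $h\ge\eta$. Hence $(\theta/H)^{1/\gamma}\le w\le w_2$.

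Pass to a subsequence along which $(w,h)(\zeta_2)$ converges. By Lemmas 3.4 and 3.1, at a later time $(w,h,X)$ converges to a point with $w<w_+$, $X=7$ and $N=7(h-w)>0$. There $F=h-w>0$. So the orbits escape by Lemma 2.2(d), a contradiction. $\square$

For $\delta\ge1$, a large density ratio no longer produces a large Reynolds number. Instead we use a shock that doubles the density.

**Proposition 5.3.** *Fix $\delta\ge0$. For all large $\gamma$, the orbit with $R_0=\frac12$ escapes.*

*Proof.* Suppose it does not escape along a sequence $\gamma\to\infty$. Then $k\sim2/\gamma$ and $\sigma\to1$.

*Step 1: the core.* Fix a large $M_1$. By Lemma 5.1, for large $\gamma$ the function $M$ reaches $M_1$ at a time $\zeta_0$. Before that time $|X|+|a|\le C(M_1)kM$ and $q\le(2/3)^{\gamma-\delta}$.

At a first zero of $Z$ in this interval we would have $1-w\ge k/3$. By (2.3),

$$Z'=-M(1-w)(w+\sigma)+qa+\delta(3-\kappa)(1-w)a\le-\tfrac13kM+o(kM)<0 .$$

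This is impossible. So $Z<0$ up to $\zeta_0$.

*Step 2: the shock.* Continue as long as $Z\le0$ and $R\le1$. Then $a>0$, $X<0$ and $(Rw)'=aRw>0$. Thus $w\ge w_0/2>\frac13$. Since $(MR^\delta)'=bMR^\delta$,

$$2^{-\delta}M_1\le M\le M_1e^{3(\zeta-\zeta_0)}.$$

Also $h\le1/M$ and $|X|\le3|w'|+3(1-w)$. For $z=-Z/M$, equation (2.3) therefore gives

$$z'=\big(1+O(1/M_1)\big)\big(|w'|+(1-w)(w+\sigma)\big). \tag{5.3}$$

So $Z$ stays negative. Since $|w'|=wMz$, we obtain

$$z'\ge z+k/6,\qquad z\ge\tfrac12\big(w(\zeta_0)-w\big),\qquad \int_{\zeta_0}^\zeta z\le C/M_1 .$$

The first and third inequalities show that $R$ reaches $1$ at a time $\zeta_1\le\zeta_0+C\log\gamma$. The second and third then give

$$\int_{\zeta_0}^{\zeta_1}(1-w)\le C/M_1+o(1).$$

Now integrate $(\log(Rw))'=a$ and (5.3). The time $\zeta_1$ does not depend on $M_1$, and $M_1$ is arbitrary. So at $\zeta_1$,

$$R=1,\qquad X<0,\qquad w\to\tfrac12,\qquad p\to\tfrac12,\qquad M\to\infty,\qquad M\le\gamma^C .$$

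*Step 3: behind the shock.* Translate $\zeta_1$ to $0$. Let $(\bar w,\bar p)$ solve

$$\bar w'=3\bar w(1-\bar w),\qquad \bar p'=-(2\bar w-1)(1-\bar w)-(3-\bar w)\bar p,\qquad \bar w(0)=\bar p(0)=\tfrac12 .$$

The function $P=\bar p/(1-\bar w)-1$ satisfies $P(0)=0$ and $P'=(4\bar w-3)P-2(1-\bar w)$. Since $\bar w\uparrow1$, we have $P\to-\infty$. Fix $S$ with $\bar p(S)<0$.

Fix a small $\epsilon>0$. Let $\zeta_2\le S$ be the largest time with $\int_0^{\zeta_2}X_+\le\epsilon$. On $[0,\zeta_2]$ we have $w\le\bar w+C\epsilon<w_+$. So $X$ is first negative, and remains positive if it changes sign.

On the negative part, $|X|/M\le p$, and (2.4) gives $(w+p)'\le C+Cp$. Hence $h\le\gamma p\le C\gamma$ and $M\le\gamma^C$ there. It follows that

$$\int X_-=\log R=\frac{\log(Mh)}{\gamma-\delta}\to0 .$$

Thus $M\to\infty$ uniformly on $[0,\zeta_2]$. By (2.1), (2.4) and Gronwall's inequality,

$$(w,p)=(\bar w,\bar p)+O(\epsilon)+o(1).$$

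If $\zeta_2=S$, then $X\ge-pM\ge cM$ on a fixed interval ending at $S$. This contradicts $\int X_+\le\epsilon$. So $\int_0^{\zeta_2}X_+=\epsilon$.

Consider the final subinterval that carries half of this integral. On it $h\le C\gamma e^{-\gamma\epsilon/2}\to0$, $w_-<w<w_+$ and $B\ge-k$. Hence $X'\ge MX/4$, and $X(\zeta_2)\to\infty$. Lemma 2.2(d) applies at $\zeta_2$, a contradiction. $\square$

Propositions 4.2, 5.2 and 5.3 prove Theorem 1.

## 6. Proof of Theorem 2

Put $\phi=\log\rho$ and $\Phi=(\phi,u)$. Write (1.1) as $\partial_t\Phi=\mathcal N(\Phi)$, that is,

$$
\phi_t=-u\cdot\nabla\phi-\operatorname{div}u,\qquad 
u_t=-u\cdot\nabla u-e^{(\gamma-1)\phi}\nabla\phi+e^{(\delta-1)\phi}\big(\mathcal Lu+\delta\,\mathbb Su\,\nabla\phi\big).
$$

Here $\mathcal L=\mu_1\Delta+(\mu_1+\mu_2)\nabla\operatorname{div}$, and $\mu_1+\mu_2>0$.

We use the classical local theory [12]. For $s\ge4$, data in $H^s$ have a unique local solution in $C_tH^s$, which continues while its $H^s$ norm is bounded. Higher regularity and radial symmetry persist. Solutions depend continuously in $H^s$ on data ranging over a finite-dimensional subspace of $C_c^\infty$.

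Let $\Phi_{\rm ss}$ be the solution from Theorem 1. We take $T$ small, so that $L\le1$.

### 6.1 A weight

Let $\omega_0(r)\ge r$ be smooth and positive, constant near $0$, and equal to $r$ for large $r$. Put $\omega=\omega_0\exp(\Gamma\langle r\rangle^{-\lambda})$. For large $\Gamma$,

$$
w\Big(\frac{r\omega_r}{\omega}-1\Big)+|rw_r|\le-c\langle r\rangle^{-\lambda}. \tag{6.1}
$$

Indeed, the factor containing $\Gamma$ contributes $-\Gamma\lambda wr^2\langle r\rangle^{-\lambda-2}$, and $\inf w>0$. The other terms are $O(\langle r\rangle^{-\lambda})$ by (1.3), and their sum tends to $-w_0$ as $r\to0$.

We use two settings, labelled by $\iota\in\{0,1\}$.

- *Exact* ($\iota=0$): $\bar\Phi=\Phi_{\rm ss}$ and $W=L\omega(|x|/L)$.
- *Truncated* ($\iota=1$): $\bar\Phi=\chi(x)\Phi_{\rm ss}$ and $W=\vartheta\big(L\omega(|x|/L)\big)$.

Here $\chi$ is a radial cutoff, equal to $1$ on $|x|\le2$ and to $0$ on $|x|\ge3$. The function $\vartheta$ is smooth and nondecreasing, equal to the identity on $[0,1]$, and constant on $[2,\infty)$.

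In both settings (1.3) gives

$$
|\nabla W|\le C,\quad|\partial_tW|\le CW^{1-\lambda},\quad e^{\bar\phi}\asymp W^{-k},\quad
|\nabla^{j+1}\bar\phi|\le C_jW^{-j-1},\quad|\nabla^j\bar u|\le C_jW^{-\sigma-j}.
$$

In particular $e^{(\delta-1)\bar\phi}\asymp W^{2-\lambda}$ and $e^{(\gamma-1)\bar\phi}\asymp W^{-2\sigma}$.

The matrix $\nabla U$ is symmetric, with eigenvalues $w-1$ and $w-1+rw_r$. Since $\dot L/L=-L^{-\lambda}$, (6.1) yields the matrix inequality

$$
\big[(\partial_t+\bar u\cdot\nabla)\log W\big]I-\nabla\bar u\le\big(-cW^{-\lambda}+C\iota\big)I. \tag{6.2}
$$

For a pair $f=(\psi,v)$, put

$$\psi_j=W^j|\nabla^j\psi|,\qquad v_j=W^{j+\sigma}|\nabla^jv|,\qquad |f|_j^2=\sum_{i\le j}(\psi_i^2+v_i^2).$$

For $\alpha\in\{1,2\}$, let $d\mathfrak m=W^{-2\alpha-3}dx$ and $g=1+\langle x/L\rangle^{-1}$. Define

$$E_{s,\alpha}[f]=\int\big(\psi_s^2+v_s^2+g|f|_0^2\big)\,d\mathfrak m .$$

Since $W$ is Lipschitz, integration by parts gives

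$$\|\psi_j\|^2\le C\|\psi_{j-1}\|\big(\|\psi_j\|+\|\psi_{j+1}\|\big)$$

in $L^2$ weighted by any power of $W$, and likewise for $v$. So intermediate derivatives interpolate, and $E_{s,\alpha}\asymp\int|f|_s^2\,d\mathfrak m$. Sobolev's inequality on the balls $B(x,cW(x))$ gives

$$|f|_{s-2}\le CW^\alpha E_{s,\alpha}^{1/2}. \tag{6.3}$$

### 6.2 The energy estimate

All solutions and sources below have $E_{s,\alpha}$ locally bounded in time for every $s$. This justifies the integrations by parts.

**Lemma 6.1.** *For each sufficiently large $s$ there are $C,Y,\epsilon>0$ such that the following holds. If $\partial_tf=D\mathcal N(\bar\Phi)f+F$, then $E=E_{s,\alpha}[f]$ satisfies*

$$
\frac{dE}{dt}\le C\iota E+CL^{-\lambda}\int_{|x|\le YL}|f|_0^2\,d\mathfrak m+2E^{1/2}E_{s,\alpha}[F]^{1/2}. \tag{6.4}
$$

*In the truncated setting with $\alpha=1$, the same holds for solutions of $\partial_tf=\mathcal N(\bar\Phi+f)-\mathcal N(\bar\Phi)+F$ as long as $E\le\epsilon$.*

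*Proof.* The source is handled by Cauchy–Schwarz, so take $F=0$. We treat the nonlinear case. The linear case is the same, with $\bar\Phi$ in place of $\Phi=\bar\Phi+f$ in the coefficients.

In this proof $c$ and $C$ are independent of $s$, while $C_s$ is not. By (6.3), $|f|_{s-2}\le C_s\epsilon^{1/2}\le1$. In every product below, at most one factor is a derivative of $f$ of order greater than $s-2$. Put $\ell=v_s+|f|_{s-1}$.

*Density.* We have $(\partial_t+u\cdot\nabla)\psi=-\operatorname{div}v-v\cdot\nabla\bar\phi$. Apply $\nabla^s$. The commutator contains $s$ terms in which $\nabla u$ acts on one index of $\nabla^s\psi$. Combine them with the transport derivative of $W^{2s}$, using (6.2). This gives

$$
\frac d{dt}\int\psi_s^2\,d\mathfrak m\le\int W^{-\lambda}\Big[(-cs+C+C_s\epsilon^{1/2})\psi_s^2+C\psi_sv_{s+1}+C_s\psi_s\ell\Big]d\mathfrak m+C_s\iota E .
$$

*Velocity.* Apply $\nabla^{s-1}$ to the equation for $v$. We get

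$$
\partial_t\nabla^{s-1}v=e^{(\delta-1)\phi}\mathcal L\nabla^{s-1}v+\mathcal G,\qquad W^{s-1+\sigma+\lambda}|\mathcal G|\le C\psi_s+C_s\ell .
$$

The constant in front of $\psi_s$ is independent of $s$, because $\nabla\phi$ enters the equation linearly.

Differentiate once more and pair with $W^{2s+2\sigma}\nabla^sv\,d\mathfrak m$. Integrate by parts in the terms containing $\mathcal L\nabla^sv$ and $\nabla\mathcal G$. Young's inequality gives

$$
\frac d{dt}\int v_s^2\,d\mathfrak m\le\int W^{-\lambda}\big[-cv_{s+1}^2+C\psi_s^2+C_s\ell^2\big]d\mathfrak m .
$$

*Lowest order.* The equations give $|\partial_tf|_0\le CW^{-\lambda}|f|_2$. Hence

$$
\frac d{dt}\int g|f|_0^2\,d\mathfrak m\le\int\big(g_t|f|_0^2+CW^{-\lambda}\ell^2\big)d\mathfrak m .
$$

Add the three inequalities. Take $s$ large and then $\epsilon$ small, so that the top-order terms contribute $-c(\psi_s^2+v_{s+1}^2)$. Interpolating $\ell$, we obtain

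$$\frac{dE}{dt}\le C_s\iota E+\int(g_t+C_sW^{-\lambda})|f|_0^2\,d\mathfrak m .$$

With $r=|x|/L$ we have $g_t=-L^{-\lambda}r^2\langle r\rangle^{-3}$. Since $\lambda>1$, there is $Y$ such that $g_t+C_sW^{-\lambda}\le C_s\iota$ for $r\ge Y$. $\square$

Fix $s$ so that Lemma 6.1 applies at all orders $\ge s-2$.

### 6.3 The linear flow

Put $\tau=-\log L$ and $\hat f(\tau,y)=(\psi,L^\sigma v)(t,Ly)$. Let $\mathcal X^j$ be the Hilbert space of radial pairs whose squared norm is $E_{j,2}$, taken in the exact setting at $L=1$. Smooth compactly supported pairs are dense in it. Write $\mathcal X=\mathcal X^{s-2}$, with norm $\|\cdot\|$.

In the exact setting, $\|\hat f\|_{\mathcal X^j}^2=L^4E_{j,2}[f]$. The linearized equation becomes

$$\partial_\tau\hat f=\mathcal A\hat f+L^\lambda\hat F,$$

where $\mathcal A:\mathcal X^{j+2}\to\mathcal X^j$ is bounded and independent of $\tau$. Estimate (6.4) becomes

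$$
\frac d{d\tau}\|\hat f\|^2\le-4\|\hat f\|^2+C\|\hat f\|_{L^2(B_Y)}^2+2\|\hat f\|\,\|L^\lambda\hat F\|. \tag{6.5}
$$

For data in $C_c^\infty$, the equation $\partial_\tau\hat f=\mathcal A\hat f$ has a solution that is locally bounded in every $\mathcal X^j$. To see this, solve the truncated linearized problem from time $\tau_0$. It is a transport–parabolic system with smooth bounded coefficients. In the variables $(\tau-\tau_0,y)$, (6.4) gives bounds independent of $\tau_0$. As $\tau_0\to\infty$, the coefficients and weights agree with the exact ones on balls that exhaust $\mathbb R^3$. Pass to a weak limit.

By (6.5) this solution is unique, and the solution maps extend to bounded operators $\mathcal S(\tau)$ on $\mathcal X$. Put $\mathcal S=\mathcal S(1)$. Then

$$\|\mathcal Sf\|^2\le e^{-4}\|f\|^2+C\int_0^1\|\mathcal S(\tau)f\|_{L^2(B_Y)}^2\,d\tau .$$

The map $f\mapsto\mathcal S(\cdot)f$ is bounded into $H^1((0,1)\times B_Y)$, hence compact into $L^2$. So the last term tends to zero along weakly null sequences. The essential norm of $\mathcal S$ is therefore at most $e^{-2}$. Its spectrum in $|z|>e^{-2}$ consists of isolated eigenvalues of finite multiplicity.

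Choose $\beta\in(1,2)$ so that there is no spectrum on $|z|=e^{-\beta}$. The Riesz projection $\Pi$ for $|z|>e^{-\beta}$ is real and has finite rank. With inverses taken on $\operatorname{Ran}\Pi$,

$$\|\mathcal S^n(1-\Pi)\|\le Ce^{-\beta n},\qquad\|\mathcal S^{-n}\Pi\|\le Ce^{\beta n}\qquad(n\ge0). \tag{6.6}$$

By density, there is a linear map $\mathcal J$ from $\operatorname{Ran}\Pi$ into radial $C_c^\infty$ pairs with $\Pi\mathcal J=\mathrm{Id}$.

### 6.4 Choice of the data

Let $\tau_0=-\log L(0)$, which is large when $T$ is small, and put $\tau_n=\tau_0+n$. Constants below are independent of $\tau_0$.

For $\xi\in\operatorname{Ran}\Pi$, let $\Phi=\chi\Phi_{\rm ss}+f$ solve (1.1) with $\hat f(\tau_0)=\mathcal J\xi$. Write $E=E_{s,1}[f]$ in the truncated setting.

The residual $\mathcal N(\chi\Phi_{\rm ss})-\chi\partial_t\Phi_{\rm ss}$ is supported in $2\le|x|\le3$. By (1.3), each of its spatial derivatives is bounded uniformly for $t<T$.

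Let $\chi_1$ be a radial cutoff, equal to $1$ on $|x|\le1$ and supported in $|x|<2$. Put $V=\widehat{\chi_1f}$. While $E\le\epsilon$, Lemma 6.1 gives

$$\frac{dE}{d\tau}\le Ce^{-\lambda\tau}+Ce^{2\tau}\|V\|^2. \tag{6.7}$$

The function $\chi_1f$ solves the exact linearized equation with a source $F$. This source consists of terms at least quadratic in $f$, and of a commutator supported where $W\asymp1$. On the support of $\chi_1$ the two weights are comparable. By (6.3),

$$|F|_{s-2}\le CW^{1-\lambda}|f|_s .$$

Hence $E_{s-2,2}[F]\le CL^{-2\lambda}$, that is, $\|L^\lambda\hat F\|\le Ce^{-2\tau}$. By (6.5), while $E\le\epsilon$,

$$\|V(\tau)-\mathcal S(\tau-\tau_n)V(\tau_n)\|\le Ce^{-2\tau_n}\qquad(\tau_n\le\tau\le\tau_{n+1}). \tag{6.8}$$

Let $\varphi:[0,\infty]\to[0,1]$ be continuous, equal to $1$ on $[0,\epsilon/4]$ and to $0$ on $[\epsilon/2,\infty]$. Define

$$e_n(\xi)=\varphi\Big(\sup_{[\tau_0,\tau_{n+1}]}E\Big)\big(V(\tau_{n+1})-\mathcal SV(\tau_n)\big),$$

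with $e_n=0$ if the solution does not reach $\tau_{n+1}$. On bounded $\tau$-intervals, $E^{1/2}$ is equivalent to the $H^s$ norm. So the local theory shows that $e_n$ is continuous in $\xi$. By (6.8), $\|e_n\|\le Ce^{-2\tau_n}$ for every $\xi$.

Since $\beta<2$, the map

$$\xi\longmapsto-\sum_{n\ge0}\mathcal S^{-n-1}\Pi e_n(\xi)$$

is continuous and takes values in a ball of radius $Ce^{-2\tau_0}$ in $\operatorname{Ran}\Pi$. By Brouwer's theorem it has a fixed point $\xi$ in that ball. For this $\xi$ we have $E(\tau_0)\le Ce^{-2\tau_0}$.

Define $V_0=\mathcal J\xi$ and $V_{n+1}=\mathcal SV_n+e_n$. The fixed-point equation gives

$$\Pi V_n=-\sum_{j\ge n}\mathcal S^{n-j-1}\Pi e_j .$$

Apply (6.6) to this sum and to the forward sum for $(1-\Pi)V_n$. We obtain $\|V_n\|\le Ce^{-\beta\tau_n}$.

As long as $E\le\epsilon/4$, the cutoff $\varphi$ equals $1$, so $V(\tau_n)=V_n$. By (6.8), $\|V(\tau)\|\le Ce^{-\beta\tau}$. Since $\beta>1$, integrating (6.7) gives

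$$E(\tau)\le C\big(e^{-2\tau_0}+e^{-\lambda\tau_0}+e^{-2(\beta-1)\tau_0}\big)<\epsilon/8$$

for large $\tau_0$. By continuity, the solution exists for all $t<T$ and satisfies $E\le\epsilon/8$.

The initial value of $\Phi$ is smooth, radial and compactly supported. By (6.3),

$$|\psi|+W^\sigma|v|\le CW,\qquad W\asymp\min(1,L+|x|).$$

In particular $\rho\asymp W^{-k}$ and $|u|\le CW^{-\sigma}$. The blow-up rates follow from $k/\lambda=1/(\gamma-\delta)$ and from $\operatorname{div}U(0)=-k\ne0$. This proves Theorem 2. $\square$
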